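# Private Halfspaces and Center Points with Nearly Linear Sample Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that halfspaces over the grid $\{-X,\dots,X\}^d$ can be learned with $(\varepsilon,\delta)$-differential privacy from $\tilde O\big(d\,(\log\frac1\delta+\log\log X)/\varepsilon\big)$ examples. Up to logarithms, the dependence on $d$ is that of non-private learning. All previous bounds were at least quadratic in $d$, and those sublogarithmic in $X$ were at least $d^{2.5}$. We obtain the same nearly linear dependence for privately solving linear inequalities and for privately finding a deep point in the convex hull of a dataset. The tool is an exponential mechanism whose base measure depends on the data through a smoothed log-determinant. We prove that, at a random output, no record has much influence on this measure.

## 1. Introduction

A dataset consists of $n$ records, and two datasets are *neighbors* if they differ in one record. An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-*differentially private* (DP) if
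$$\Pr[\mathcal A(S)\in A]\le e^\varepsilon\Pr[\mathcal A(S')\in A]+\delta$$
for all neighbors $S,S'$ and all events $A$. Throughout, $n,X\ge2$ are integers, $\varepsilon\in(0,1]$ and $\delta\in(0,1/2)$. The *grid* is $\{-X,\dots,X\}^d$.

Nissim, Stemmer and Vadhan [NSV16] showed that a Euclidean cluster in a grid can be located privately with mild dependence on both $d$ and $X$. They asked about more general settings. For the basic affine-invariant problems, which are learning a halfspace, solving linear inequalities and finding a point in the convex hull, later work achieved mild dependence on $X$. The dependence on $d$ stayed far from the lower bounds.

### 1.1 Previous results

Without privacy, $\Theta(d)$ examples are necessary and sufficient for learning halfspaces. The private bounds follow, for constant accuracy and $\varepsilon$, suppressing lower-order logarithms and the dependence on $\delta$.

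| Source | Sample complexity |
|---|---|
| Exponential mechanism [MT07, KLNRS11] | $d^2\log X$ |
| Beimel, Moran, Nissim, Stemmer [BMNS19] | $d^{4.5}\,2^{O(\log^*X)}$ |
| Kaplan, Mansour, Stemmer, Tsfadia [KMST20], with [CLNSS23] | $d^{2.5}\,2^{\log^*X}$ |
| Nissim, Tsfadia, Yan [NTY25] | $d^{5.5}\log^*X$ |
| Karni, Tsfadia [KT26] | $\min\{d^{2.5}\log^*X,\ d^{2.5}+d^{1.5}2^{\log^*X}\}$ |
| **This paper** | $d\,\log\log X$ |

The lower bounds include $\Omega(d)$ for all learners and $\Omega(d\log^*X)$ for proper ones [BNSV15]. For $\delta=0$, $\Omega(d^2\log X)$ examples are necessary [FX15]. Closing the polynomial gap in $d$ is posed as an open problem in [KT26]. It is a basic case of the question whether privacy makes PAC learning much harder [NST26].

Moran and Yan [MY26] recently obtained linear dependence on $d$ for linear *equations*. Their general bound is nearly linear in the Littlestone dimension, which for halfspaces is quadratic in $d$. For center points, the known upper bounds are $\tilde O(d^{2.5}2^{O(\log^*X)})$ [BMNS19] and $\tilde O(\mathrm{poly}(d)\log^*X)$ [NTY25]. Finding any point in the convex hull requires $\Omega(d+\log^*X)$ records [BMNS19].

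### 1.2 Results

**Theorem 1 (linear inequalities).** There is an $(\varepsilon,\delta)$-DP algorithm that receives $n$ inequalities $\langle a_i,x\rangle\ge b_i$ in $d$ variables, with integer coefficients in $[-X,X]$. With probability at least $1-\delta$, it outputs a point that violates at most
$$\mathrm{OPT}+O\Big(\frac d\varepsilon\,\log^3 n\,\log\frac{n\log X}{\delta}\Big)$$
of them. Here $\mathrm{OPT}$ is the least number violated by any point of $\mathbb R^d$.

Proposition 11 shows that an additive loss of order $\frac d\varepsilon\log\min\{X,\varepsilon/\delta\}$ is necessary, even for feasible systems.

**Theorem 2 (halfspaces).** Let $\alpha,\beta\in(0,1/2)$, and put $K=\log\frac{\log X}{\beta\delta}$ and $\kappa=\log\frac{dK}{\alpha\varepsilon}$. Halfspaces over the grid have a proper $(\varepsilon,\delta)$-DP learner with error $\alpha$ and confidence $1-\beta$ that uses
$$O\Big(\frac{d}{\alpha\varepsilon}\,\kappa^3(\kappa+K)\Big)$$
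examples in the realizable case. In the agnostic case, $O((d+\log\frac1\beta)/\alpha^2)$ additional examples suffice.

The *Tukey depth* of a point is the least number of data points in a closed halfspace containing it. The best depth that can be guaranteed, even without privacy, is $\lceil n/(d+1)\rceil$.

**Theorem 3 (center points).** There are an absolute constant $C$ and an $(\varepsilon,\delta)$-DP algorithm with the following property. Given
$$n\ge C\,\frac d\varepsilon\,\log^3n\,\log^2\frac{n\log X}\delta$$
grid points, with probability at least $1-\delta$ it outputs a point of Tukey depth $\Omega(n/(d\log n))$. In particular, this point lies in their convex hull.

A point of depth $k$ lies in every convex set that misses fewer than $k$ data points. Theorem 3 therefore gives an aggregator, in the sense of sample-and-aggregate, that works for all norms on $\mathbb R^d$ at once. Unlike the Euclidean aggregator of [NSV16], it needs the cluster to contain almost all the points.

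**Limitations.** These are bounds on sample complexity, and we do not claim polynomial running time. (Efficient algorithms with larger sample complexity appear in [KMMST25].) Our dependence on $X$ is through $\log\log X$ rather than $\log^*X$. The earlier halfspace bounds thus remain better when $X$ exceeds roughly $2^{2^{d^{1.5}}}$, and some of them also allow unevenly spaced grids.

### 1.3 The idea

The $n$ input hyperplanes cut $\mathbb R^d$ into only $n^{O(d)}$ regions. The exponential mechanism nevertheless pays $d^2\log X$, because a region can have volume $X^{-\Theta(d^2)}$. If $s_i(x)$ is the slack of the $i$-th constraint, the density
$$\sqrt{\det\textstyle\sum_i a_ia_i^\top/s_i(x)^2}$$
compensates for small volumes. Its logarithm is Vaidya's volumetric barrier [Vai96]. Deleting record $i$ multiplies this density by $\sqrt{1-\sigma_i(x)}$, where $\sigma_i(x)$ is a leverage score. So the density is stable where leverage scores are small.

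We replace the log-determinant by its Moreau envelope in the logarithms of the slacks, which penalizes large leverage scores. In one dimension, near $m$ coincident constraints, the density becomes about $\sqrt m\,e^{-M/(2m)}/|s|$ for a parameter $M$. Locations supported by few records are therefore suppressed. The main work is to prove this in $d$ dimensions without losing a factor $2^{\Omega(d)}$.

We borrow several ideas. Bounding the mass of unstable outputs by comparison with heavier stable ones is the principle of the discrete structural exponential mechanism of [MY26]. Capping leverage scores by reweighting few rows comes from [CLMMPS15]. Section 7 uses Gaussian noise shaped by a stable covariance, as in [BGSUZ21, BHS23].

## 2. The mechanism

Inequalities between vectors are coordinatewise, and $t+c$ means that the scalar $c$ is added to every coordinate. We write $\|\cdot\|$ for the Euclidean norm and $B_d$ for the unit ball.

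Fix $\gamma\in(0,1]$ and a loss $\ell:\mathbb R\to[0,1]$ that is $(1/\gamma)$-Lipschitz and constant on each of $(-\infty,-\gamma]$ and $[\gamma,\infty)$. A record is a pair $(a_i,b_i)\in\mathbb R^d\times\mathbb R$ with $\|a_i\|\le1$. For a dataset $S$ and $x\in\mathbb R^d$, put
$$s_i(x)=\langle a_i,x\rangle-b_i,\qquad t_i(x)=-\ln(|s_i(x)|+\gamma),\qquad \mathrm{Err}(x)=\sum_i\ell(s_i(x)).$$

**Parameters.** Let
$$L=\ln(1+1/\gamma),\qquad J=\lceil\log_2n\rceil,\qquad \Lambda=\ln(1000JLn^3/\delta).$$
Given $\Delta$ with
$$\frac dn\le\Delta\le\frac1{120\Lambda J^3},\tag{1}$$
set
$$M=6\Lambda J/\Delta,\qquad\lambda=\Lambda J\Delta,\qquad\theta_*=3J\Delta.$$
Then $d\le n$, $\lambda\le1$ and $\theta_*\le1/2$.

**The potential.** For $u\in\mathbb R^n$, define
$$H(u)=I+\sum_ie^{2u_i}a_ia_i^\top,\qquad\Phi(u)=\tfrac12\ln\det H(u),$$
$$\sigma_i(u)=\partial_i\Phi(u)=e^{2u_i}a_i^\top H(u)^{-1}a_i.$$
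We will use the identities
$$\det(I+W^\top W)=\det(I+WW^\top),\qquad \det(I+G)=\sum_K\det G_K.\tag{2}$$
The sum runs over all principal submatrices, and the empty one contributes $1$. By (2), $\det H(u)$ is a nonnegative combination of exponentials of linear functions of $u$, so $\Phi$ is convex. It is also nondecreasing, and $\Phi(u+c)\le\Phi(u)+cd$ for $c\ge0$. Moreover,
$$\sum_i\sigma_i(u)=d-\operatorname{tr}H(u)^{-1}\le d.\tag{3}$$

For $t\in\mathbb R^n$, let
$$F(t)=\min_u\Big\{\Phi(u)+\frac{\|t-u\|^2}{2M}\Big\}.$$
Let $u(t)$ be the unique minimizer, and call $\rho(t)=\sigma(u(t))$ the vector of *smoothed leverage scores*. First-order optimality gives
$$t=u(t)+M\rho(t),\qquad F(t)=\Phi(u(t))+\tfrac M2\|\rho(t)\|^2.\tag{4}$$
Like $\Phi$, the function $F$ is nondecreasing and satisfies $F(t+c)\le F(t)+cd$ for $c\ge0$. Also $F\le\Phi$.

**The output distribution.** Let $P_S$ be the distribution on $\mathbb R^d$ with density proportional to
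$$f_S(x)=\exp\big(F(t(x))-\lambda\,\mathrm{Err}(x)-\|x\|\big).$$
This function is integrable because $t(x)\le\ln(1/\gamma)$. Define the *stable set*
$$\mathcal G_S=\{x:\ \rho_i(t(x))\le\theta_*\text{ for all }i\}.$$

**Theorem 4.** Assume (1).

- **(a)** $P_S(\mathcal G_S)\ge1-\delta/4$ for every dataset $S$.
- **(b)** Sampling from $P_S$ is $(120\Lambda J^3\Delta,\ \delta)$-DP.
- **(c)** With probability at least $1-\delta$, a sample $x\sim P_S$ satisfies
$$\mathrm{Err}(x)\le\min_{\|x^*\|\le1}\mathrm{Err}(x^*)+10d/\Delta.$$

Theorem 4 holds for arbitrary real data. The margin $\gamma$ enters only through $\log\log(1/\gamma)$. We prove the theorem in Sections 3–5.

## 3. Capping and cells

### 3.1 Order properties

Suppose $c\ge0$ and $u'\le u+c$. Then $H(u')\preceq e^{2c}H(u)$, and hence
$$u'_i=u_i+c\quad\Longrightarrow\quad\sigma_i(u')\ge\sigma_i(u).\tag{5}$$
The smoothed scores inherit this property.

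**Lemma 5.** Let $c\ge0$ and $t'\le t+c$.

- **(a)** $u(t')\le u(t)+c$.
- **(b)** If $t'_i=t_i+c$, then $\rho_i(t')\ge\rho_i(t)$.
- **(c)** If $c=0$ and $t',t$ agree outside a set $T$, then $\sum_{i\in T}\rho_i(t')\le\sum_{i\in T}\rho_i(t)$.

Consequently $\rho$ is $(2/M)$-Lipschitz in the maximum norm.

*Proof.* (a) Suppose the largest coordinate of $u(t')-u(t)$ is the $i$-th and equals $m>c$. By (5), $\rho_i(t')\ge\rho_i(t)$. Then (4) gives $t'_i-t_i\ge m>c$, a contradiction.

(b) By (a), $M\rho_i(t')=t'_i-u_i(t')\ge t_i-u_i(t)=M\rho_i(t)$.

(c) By (a) and (3), the sum of all the scores at $t'$ is at most their sum at $t$. By (b), each score outside $T$ is at least as large at $t'$ as at $t$.

The Lipschitz bound follows from (a) and (4). ∎

Fix $\theta>0$. Call a vector $t$ *light* if $\rho_i(t)\le\theta$ for all $i$.

**Lemma 6 (capping).** For every $t$ there is a greatest light vector $\hat t\le t$. Let $T=\{i:\hat t_i<t_i\}$.

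- **(a)** $\rho_i(\hat t)=\theta$ for $i\in T$. In particular, $|T|\le d/\theta$.
- **(b)** Let $\eta\ge0$. Suppose $t'\ge\hat t-\eta$, and $t'_i\le t_i+\eta$ for all $i\notin T$. Then $\|\hat t'-\hat t\|_\infty\le\eta$. In particular, $t\mapsto\hat t$ is continuous.

*Proof.* The light vectors form a closed set. By Lemma 5(b), this set is closed under coordinatewise maxima and under subtracting nonnegative constants. It contains $t-c$ for large $c$, since $\rho_i(t-c)\le e^{2(t_i-c)}$. The coordinatewise supremum of the light vectors below $t$ is therefore light. This is $\hat t$.

(a) Suppose $i\in T$ and $\rho_i(\hat t)<\theta$. Raise $\hat t_i$ slightly. The $i$-th score stays below $\theta$ by continuity, and the other scores do not increase, by Lemma 5(b). This contradicts maximality. The bound on $|T|$ follows from (3).

(b) The vector $\hat t-\eta$ is light and below $t'$, so $\hat t'\ge\hat t-\eta$. Suppose that $m=\max_i(\hat t'_i-\hat t_i)>\eta$. For $c\in[\eta,m)$, the vector $q=\max(\hat t,\hat t'-c)$ is light and exceeds $\hat t$ in some coordinate. Outside $T$ we have $q_i\le t_i$, because $\hat t_i'-c\le t_i'-\eta\le t_i$. On $T$ we have $q_i\le\hat t_i+m-c\le t_i$ once $c$ is close to $m$. This again contradicts maximality. ∎

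Part (b) places no upper bound on $t'_i$ for $i\in T$. The capped vector therefore barely changes when a point approaches or crosses the hyperplanes in $T$.

### 3.2 Cells

Keep $\theta$ fixed and put $r=1/(20n)$. For $x\in\mathbb R^d$, let $\hat t(x)$ and $T(x)$ be the result of applying Lemma 6 to $t(x)$. Define
$$E(x)=\{\xi:\ \xi^\top H(\hat t(x))\,\xi\le r^2\},\qquad C(x)=x+E(x).$$
We call $C(x)$ the *cell* of $x$. Also define the reference weight
$$m(x)=\exp\Big(F(\hat t(x))-\lambda|T(x)|-\lambda\sum_{i\notin T(x)}\ell(s_i(x))-\|x\|\Big).$$

**Lemma 7.** Let $y\in C(x)$, and write $\hat t=\hat t(x)$ and $T=T(x)$.

- **(a)** $\|y-x\|\le r$ and $t(y)\ge\hat t-r$.
- **(b)** For $i\notin T$, we have $t_i(y)\le\hat t_i+2r$ and $|\ell(s_i(y))-\ell(s_i(x))|\le3r$.
- **(c)** $e^{-2r}E(x)\subseteq E(y)\subseteq e^{2r}E(x)$.
- **(d)** $f_S(y)\ge e^{-1/4}m(x)$.

*Proof.* The definition of $E(x)$ gives $\|y-x\|\le r$ and $|s_i(y)-s_i(x)|\le re^{-\hat t_i}$. Thus
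$$e^{-t_i(y)}\le e^{-t_i(x)}+re^{-\hat t_i}\le(1+r)e^{-\hat t_i},$$
which proves (a).

For $i\notin T$, we have $|s_i(y)-s_i(x)|\le r(|s_i(x)|+\gamma)$. Hence $t_i(y)\le\hat t_i-\ln(1-r)\le\hat t_i+2r$. If $|s_i(x)|\ge2\gamma$, both slacks lie in the same half-line on which $\ell$ is constant. Otherwise they differ by at most $3r\gamma$. This proves (b).

By (a), (b) and Lemma 6(b), $\|\hat t(y)-\hat t\|_\infty\le2r$, which gives (c).

Finally, (a) gives $F(t(y))\ge F(\hat t)-rd$. Together with (b), this yields $f_S(y)\ge e^{-rd-3rn-r}m(x)\ge e^{-1/4}m(x)$. ∎

The next lemma turns comparisons within cells into global comparisons, at a constant cost. We write $\operatorname{avg}_A g$ for the Lebesgue average of $g$ over $A$.

**Lemma 8.** For every measurable $g\ge0$,
$$e^{-1/5}\int g\ \le\ \int\big(\operatorname{avg}_{C(x)}g\big)\,dx\ \le\ e^{1/5}\int g.$$

*Proof.* By Tonelli's theorem, the middle expression equals $\int g(y)k(y)\,dy$, where
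$$k(y)=\int\frac{\mathbf 1[y\in C(x)]}{\operatorname{vol}E(x)}\,dx.$$
If $y\in C(x)$, Lemma 7(c) gives $x\in y+e^{2r}E(y)$ and $\operatorname{vol}E(x)\ge e^{-2rd}\operatorname{vol}E(y)$. So $k(y)\le e^{4rd}$.

If $x\in y+e^{-2r}E(y)$, apply Lemma 7(c) with $x$ and $y$ exchanged. It gives $y\in C(x)$ and $\operatorname{vol}E(x)\le e^{2rd}\operatorname{vol}E(y)$. So $k(y)\ge e^{-4rd}$. Finally, $4rd\le1/5$. ∎

**Lemma 9.** Let $H\succeq I$, let $E=\{\xi:\xi^\top H\xi\le R^2\}$, and let $G_{ij}=a_i^\top H^{-1}a_j$. For every $x$ and every $K\subseteq[n]$ of size $k$,
$$\operatorname{avg}_{y\in x+E}\Big[\sqrt{\det G_K}\prod_{i\in K}e^{t_i(y)}\Big]\le\Big(\frac{d\ln(1+R/\gamma)}R\Big)^k.$$

*Proof.* We may assume that $k\ge1$ and $\det G_K>0$, so $k\le d$. For $\xi$ uniform in $E$, the vector $(\langle a_i,\xi\rangle)_{i\in K}$ lies in $[-R,R]^k$. Its density is at most
$$\frac{\operatorname{vol}(RB_{d-k})}{\operatorname{vol}(RB_d)\sqrt{\det G_K}}\le\frac{(d/(2R))^k}{\sqrt{\det G_K}}.$$
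Here we used $\operatorname{vol}B_j\ge\frac2j\operatorname{vol}B_{j-1}$, which holds because $B_j$ contains a double cone over $B_{j-1}$. The claim follows since, for every $s$,
$$\int_{-R}^R\frac{d\tau}{|s+\tau|+\gamma}\le2\ln(1+R/\gamma).\qquad∎$$

## 4. Large leverage is unlikely: proof of Theorem 4(a)

**Step 1: choosing a threshold.** For $y\in\mathbb R^d$ and $z\ge0$, let
$$\Gamma_y(z)=\sum_i\big(\rho_i(t(y))-z\big)_+.$$
For each of the $J$ thresholds $\theta\in\{\Delta,3\Delta,\dots,(2J-1)\Delta\}$, define
$$\mathcal B_\theta=\{y:\ \Gamma_y(\theta+\Delta)>0\ \text{ and }\ \Gamma_y(\theta-\Delta)\le2\,\Gamma_y(\theta+\Delta)\}.$$
If $y\notin\mathcal G_S$, then $\Gamma_y(2J\Delta)\ge\Delta$, while $\Gamma_y(0)\le d\le2^J\Delta$. The sequence $\Gamma_y(0),\Gamma_y(2\Delta),\dots,\Gamma_y(2J\Delta)$ therefore cannot drop by a factor of more than two at every step. So $y$ lies in some $\mathcal B_\theta$, and it suffices to prove that $P_S(\mathcal B_\theta)\le\delta/(4J)$ for each threshold.

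Fix a threshold $\theta$ and use the cells that it defines. Fix $x\in\mathbb R^d$ and $y\in C(x)\cap\mathcal B_\theta$. Write
$$t=t(y),\quad u=u(t),\quad\rho=\rho(t),$$
$$\hat t=\hat t(x),\quad\hat u=u(\hat t),\quad\hat\rho=\rho(\hat t),\quad T=T(x),\quad D=\|\rho-\hat\rho\|.$$
By (4) and Lemma 6(a),
$$\hat t\le\hat u+M\theta,\quad\text{with equality on }T.\tag{6}$$

**Step 2: few records are capped.** We claim that
$$|T|\le D^2/\Delta^2.\tag{7}$$
Let $q$ equal $\max(t_i,\hat t_i)$ on $T$ and $\hat t_i$ elsewhere. Lemma 5(c) gives $\sum_{i\in T}\rho_i(q)\ge\theta|T|$. By Lemma 7, $\|q-t\|_\infty\le2r$, so $\|\rho(q)-\rho\|_\infty\le4r/M\le\Delta/2$. Hence
$$\tfrac\Delta2|T|\le\sum_{i\in T}(\rho_i-\theta+\Delta)\le\Gamma_y(\theta-\Delta)\le2\,\Gamma_y(\theta+\Delta).$$
On the other hand, $\hat\rho\le\theta$, and $z^2\ge4\Delta(z-\Delta)_+$ for all $z$. Therefore
$$D^2\ge\sum_i(\rho_i-\theta)_+^2\ge4\Delta\,\Gamma_y(\theta+\Delta).$$
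These two inequalities give (7).

**Step 3: the smoothing pays for the capped records.** Put $v=t-M\hat\rho-\Lambda\mathbf 1_T$. Then $v-u=M(\rho-\hat\rho)-\Lambda\mathbf 1_T$, and convexity of $\Phi$ gives
$$\Phi(u)\le\Phi(v)-M\langle\rho,\rho-\hat\rho\rangle+\Lambda\sum_{i\in T}\rho_i.$$
Substituting this in (4),
$$F(t)-F(\hat t)\le\Phi(v)-\Phi(\hat u)-\tfrac M2D^2+\Lambda\sum_{i\in T}\rho_i.$$
By Cauchy–Schwarz and (7),
$$\sum_{i\in T}\rho_i\le\theta|T|+\sqrt{|T|}\,D\le(\theta+\Delta)\frac{D^2}{\Delta^2}\le\frac{2JD^2}\Delta.$$
Also $\lambda|T|\le\Lambda JD^2/\Delta$. Since $M/2=3\Lambda J/\Delta$, we conclude that
$$F(t)+\lambda|T|\le F(\hat t)+\Phi(v)-\Phi(\hat u).\tag{8}$$

**Step 4: expanding the determinant.** Outside $T$, Lemma 7(b) gives $v_i\le\hat u_i+2r$. On $T$ we have $v_i=t_i-M\theta-\Lambda$. Let $W$ be the matrix with rows $e^{t_i-\Lambda}a_i^\top$ for $i\in T$. Then
$$H(v)\preceq e^{4r}\big(H(\hat u)+e^{-2M\theta}W^\top W\big).$$
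By (6), $H(\hat u)\succeq e^{-2M\theta}H(\hat t)$. It follows that
$$\frac{\det H(v)}{\det H(\hat u)}\le e^{4rd}\det\big(I+e^{-2M\theta}WH(\hat u)^{-1}W^\top\big)\le e^{4rd}\det\big(I+WH(\hat t)^{-1}W^\top\big).$$
Put $G_{ij}=a_i^\top H(\hat t)^{-1}a_j$. Expand by (2) and use subadditivity of the square root:
$$e^{\Phi(v)-\Phi(\hat u)}\le e^{2rd}\big(1+Q(y)\big),\qquad Q(y)=\sum_{\emptyset\ne K\subseteq T}\sqrt{\det G_K}\prod_{i\in K}e^{t_i(y)-\Lambda}.\tag{9}$$

We next show that $Q(y)\ge1$. Since $y\in\mathcal B_\theta$, some index $i$ has $\rho_i>\theta+\Delta$. Lemmas 7(a) and 5(a) give $u\ge\hat u-r$. With (4) and (6), this yields
$$t_i=u_i+M\rho_i\ge\hat t_i+M\Delta-r.$$
By Lemma 7(b), $i\in T$. So (5) and (6) give
$$e^{2\hat t_i}G_{ii}=\sigma_i(\hat t)\ge\sigma_i(\hat u)=\theta\ge1/n.$$
The term $K=\{i\}$ of $Q(y)$ is therefore at least $n^{-1/2}e^{6\Lambda J-r-\Lambda}\ge1$.

Combining this with (8), (9) and Lemma 7(a,b), we obtain
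$$f_S(y)\le2e^{2rd+3rn+r}\,m(x)\,Q(y)\le2e^{3/10}\,m(x)\,Q(y)\qquad\text{for all }y\in C(x)\cap\mathcal B_\theta.\tag{10}$$

**Step 5: integrating.** The formula for $Q$ makes sense on all of $C(x)$, since $T$ and $G$ depend only on $x$. Put $p=dLe^{-\Lambda}/r$. Then $np\le20n^3Le^{-\Lambda}=\delta/(50J)$, and Lemma 9 gives
$$\operatorname{avg}_{C(x)}Q\le(1+p)^n-1\le2np.$$
By (10) and Lemma 7(d), every $x$ satisfies
$$\operatorname{avg}_{C(x)}\big(f_S\mathbf 1_{\mathcal B_\theta}\big)\le4e^{11/20}\,np\,\operatorname{avg}_{C(x)}f_S\le7np\,\operatorname{avg}_{C(x)}f_S.$$
Integrate over $x$ and apply Lemma 8 to both sides. This gives
$$P_S(\mathcal B_\theta)\le7e^{2/5}np\le11np\le\frac\delta{4J}.\qquad∎$$

## 5. Privacy and accuracy

### 5.1 Deleting a record

Fix $t$ and an index $i$. Write $u=u(t)$, $\rho=\rho(t)$ and $H=H(u)$, and put
$$w_j=e^{u_j}a_j,\qquad\Pi_{jk}=w_j^\top H^{-1}w_k.$$
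Then $0\preceq\Pi\preceq I$ and $\Pi_{jj}=\rho_j<1$. Hence
$$\Pi_{jk}^2\le\rho_j\rho_k,\qquad\sum_k\Pi_{jk}^2\le\rho_j.\tag{11}$$
A superscript $0$ denotes a quantity computed with record $i$ deleted. We may regard $\Phi^0$ as a function on $\mathbb R^n$ that ignores coordinate $i$, so that $\sigma_i^0=0$. By the Sherman–Morrison formula and (11),
$$\sigma^0_j(u)-\rho_j=\frac{\Pi_{ij}^2}{1-\rho_i}\ge0\quad(j\ne i),\qquad\sum_{j\ne i}\big(\sigma_j^0(u)-\rho_j\big)\le\rho_i.\tag{12}$$
In particular, $\|\sigma^0(u)-\rho\|^2\le2\rho_i^2$.

In the definition of $F^0(t)$, bound $\Phi^0$ from below by its tangent plane at $u$ and then minimize. This gives
$$F^0(t)\ge\Phi^0(u)+M\langle\sigma^0(u),\rho\rangle-\tfrac M2\|\sigma^0(u)\|^2.$$
We also have $\Phi(u)-\Phi^0(u)=-\frac12\ln(1-\rho_i)$, and $\Phi^0\le\Phi$ everywhere. So (4) shows that, whenever $\rho_i\le1/2$,
$$0\le F(t)-F^0(t)\le-\tfrac12\ln(1-\rho_i)+\tfrac M2\|\sigma^0(u)-\rho\|^2\le\rho_i+M\rho_i^2.\tag{13}$$
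The first inequality holds without any condition on $\rho_i$.

### 5.2 Proof of Theorem 4(b)

Let $S$ and $S'$ differ in record $i$. They have the same function $x\mapsto F^0(t(x))$, and their values of $\mathrm{Err}(x)$ differ by at most one. By (13),
$$f_S\le e^{\zeta}f_{S'}\ \text{ on }\mathcal G_S,\qquad\text{where }\ \zeta=\theta_*+M\theta_*^2+\lambda\le58\Lambda J^3\Delta.$$
The same holds with $S$ and $S'$ exchanged. Part (a) then gives $(1-\delta/4)\int f_{S'}\le e^\zeta\int f_S$. Thus every event $A$ satisfies
$$(1-\delta/4)\,P_S(A\cap\mathcal G_S)\le e^{2\zeta}P_{S'}(A).$$
Using part (a) once more, $P_S(A)\le e^{2\zeta}P_{S'}(A)+\delta/2$. ∎

### 5.3 Proof of Theorem 4(c)

We first bound the total base measure. Use $F\le\Phi$, the expansion (2), and Lemma 9 with $H=I$. Since $\ln(1+R/\gamma)\le(1+R)L$,
$$\int_{RB_d}e^{F(t(x))}dx\le\operatorname{vol}(B_d)\sum_{k\le d}\binom nkR^{d-k}\big(d(1+R)L\big)^k\le\operatorname{vol}(B_d)\,(1+R)^d(1+ndL)^d.$$
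Multiply by $e^{-R}$ and integrate over $R\ge0$:
$$\int e^{F(t(x))-\|x\|}dx\le e\,d!\,(1+ndL)^d\operatorname{vol}(B_d).\tag{14}$$

Now let $\|x^*\|\le1$, and consider its cell for the threshold $\theta=\Delta$. We have $|T|\le d/\Delta$. By (6),
$$F(\hat t)\ge\Phi(\hat u)\ge\Phi(\hat t)-M\Delta d.$$
The cell has volume $r^de^{-\Phi(\hat t)}\operatorname{vol}(B_d)$. Since $M\Delta d+\lambda d/\Delta=7\Lambda Jd$, Lemma 7(d) gives
$$\int f_S\ge r^d\operatorname{vol}(B_d)\exp\big(-\tfrac54-7\Lambda Jd-\lambda\,\mathrm{Err}(x^*)\big).\tag{15}$$
By the definition of $\Lambda$, we have $e^{9/4}\,d!\,\big(20n(1+ndL)\big)^d\le e^{2\Lambda d}$. So (14) and (15) give
$$P_S\big[\mathrm{Err}(x)>\mathrm{Err}(x^*)+10d/\Delta\big]\le e^{-10\Lambda Jd+9\Lambda Jd}\le\delta.\qquad∎$$

## 6. Linear inequalities and halfspaces

The following standard perturbation argument gives a rounding map that does not look at the data. For a positive integer $Y$, put $\tau_Y=1/(2(d+1)!\,Y^d)$.

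**Lemma 10.** There is a map $\mathrm{Round}_Y:\mathbb R^d\to\mathbb R^d$ with the following property. For every integer vector $(a,b)$ with entries in $[-Y,Y]$,
$$\langle a,x\rangle\ge b-\tau_Y\quad\Longrightarrow\quad\langle a,\mathrm{Round}_Y(x)\rangle\ge b.$$

*Proof.* Given $x$, consider the system of all inequalities $\langle a,z\rangle\ge b$ for which the premise holds. It suffices to show that this system is feasible, because we can then fix one solution for each of the finitely many possible systems.

Suppose it is infeasible. By Farkas' lemma, there are $c_j\ge0$ with $\sum c_ja_j=0$ and $\sum c_jb_j=1$. A basic solution has at most $d+1$ nonzero entries, each at most $d!\,Y^d$ by Cramer's rule. Then
$$0=\sum_j c_j\langle a_j,x\rangle\ge1-\tau_Y\sum_j c_j\ge\tfrac12,$$
a contradiction. ∎

**Proof of Theorem 1.** We may assume $d\le n$, since otherwise the bound is trivial. By Cramer's rule, every feasible subsystem has a solution of norm at most $R=d\cdot d!\,X^d$. Apply the mechanism with
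$$s_i(x)=\frac{\langle a_i,Rx\rangle-b_i+\tau_X}{RdX},\qquad\gamma=\frac{\tau_X}{RdX}.$$
Each $s_i$ has gradient of norm at most one. Let $\ell$ equal $1$ on $(-\infty,0]$, equal $0$ on $[\gamma,\infty)$, and be linear in between. Then $\min_{\|x^*\|\le1}\mathrm{Err}(x^*)\le\mathrm{OPT}$. Moreover $L=O(d\log(dX))$, so $\Lambda=O(\log(n\log X/\delta))$.

Set $\Delta=\varepsilon/(120\Lambda J^3)$. If $\Delta<d/n$, then $10d/\Delta>n$, and we output $0$. Otherwise, sample $x\sim P_S$ and output $\mathrm{Round}_X(Rx)$.

The algorithm is $(\varepsilon,\delta)$-DP by Theorem 4(b). By Lemma 10, its output satisfies every inequality with $s_i(x)>0$, so it violates at most $\mathrm{Err}(x)$ inequalities. By Theorem 4(c), this is at most $\mathrm{OPT}+1200\,d\Lambda J^3/\varepsilon$ with probability at least $1-\delta$. ∎

**Proof of Theorem 2.** The grid is finite, so every halfspace $h$, with values $\pm1$, has a representation $(w,w_0)$ satisfying $h(p)(\langle w,p\rangle-w_0)\ge1$ at all grid points $p$. Turn each example $(p_i,y_i)$ into the inequality $y_i(\langle w,p_i\rangle-w_0)\ge1$ in $d+1$ variables. Apply Theorem 1 with $\min\{\delta,\beta/2\}$ in place of $\delta$. With probability at least $1-\beta/2$, the resulting halfspace has empirical error within
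$$O\Big(\frac{d\log^3n\,(\log n+K)}{\varepsilon n}\Big)$$
of the best halfspace. For the stated sample size, this is at most $\alpha/2$.

Halfspaces have VC dimension $d+1$. We use two standard bounds [BEHW89, AB99], each valid with probability at least $1-\beta/2$. In the realizable case, $O((d\log\frac1\alpha+\log\frac1\beta)/\alpha)$ examples ensure that every halfspace with empirical error at most $\alpha/2$ has true error at most $\alpha$. In the agnostic case, $O((d+\log\frac1\beta)/\alpha^2)$ examples ensure that all empirical errors are within $\alpha/4$ of the true errors. The theorem follows. ∎

A routine packing argument shows that Theorem 1 is nearly optimal.

**Proposition 11.** Let $p=1/X+\delta/\varepsilon$ and $m=\lfloor\frac1{2\varepsilon}\ln\frac1{4p}\rfloor$. Suppose $m\ge1$ and $n\ge2dm$. For every $(\varepsilon,\delta)$-DP algorithm, there is a feasible instance on which it violates at least $dm/2$ inequalities with probability at least $1/2$.

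*Proof.* Draw $c$ uniformly from $\{1,\dots,X\}^d$. For each $j$, include $m$ copies of $x_j\ge c_j$ and $m$ copies of $-x_j\ge-c_j$. Pad the instance with copies of $0\ge0$.

If the $2m$ records for coordinate $j$ are replaced by $0\ge0$, the output is independent of $c_j$, so $x_j=c_j$ with probability at most $1/X$. By group privacy, on the original instance this probability is at most $e^{2m\varepsilon}p\le1/4$. By Markov's inequality, with probability at least $1/2$, at least $d/2$ coordinates are wrong. Each wrong coordinate violates $m$ inequalities. Some fixed $c$ attains this probability. ∎

For example, take $\delta=n^{-2}$ and $n\le X\le2^n$. Whenever the bound in Theorem 1 is nontrivial, it is within a factor $O(\log^3n)$ of this lower bound.

## 7. Center points

We use the mechanism as a private preconditioner. A sample $y\sim P_S$ determines weights $e^{u_j}$ under which all leverage scores are small. We show that these weights are stable, and release the weighted sum of the data with Gaussian noise.

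Two distributions are $(\varepsilon,\delta)$-*close* if they satisfy the DP inequality in both directions.

**Lemma 12.** Let $\Sigma,\Sigma'$ be positive definite. Suppose
$$\|\Sigma^{-1/2}(\mu-\mu')\|\le\alpha_1\le1,\qquad\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_F\le\alpha_2\le\tfrac14.$$
Then $\mathcal N(\mu,\Sigma)$ and $\mathcal N(\mu',\Sigma')$ are $\big(O(\alpha_1\sqrt{\ln(1/\delta)}+\alpha_2\ln(1/\delta)),\ \delta\big)$-close.

*Proof.* Change coordinates so that $\Sigma=I$. Write $\Sigma'^{-1}=I+A$ and $h=\mu-\mu'$, so that $\|A\|_F\le2\alpha_2$. At the point $\mu+g$, the log-likelihood ratio is
$$\tfrac12\big(g^\top Ag-\ln\det(I+A)\big)+h^\top(I+A)g+\tfrac12h^\top(I+A)h.$$
We have $|\operatorname{tr}A-\ln\det(I+A)|=O(\|A\|_F^2)$. For a standard Gaussian $g$, the Hanson–Wright inequality [RV13] gives $|g^\top Ag-\operatorname{tr}A|=O(\|A\|_F\ln(1/\delta))$ with probability at least $1-\delta/2$. The linear term is $O(\alpha_1\sqrt{\ln(1/\delta)})$ with probability at least $1-\delta/2$. This proves one direction. The same argument proves the other, since exchanging the distributions at most doubles $\alpha_1$ and $\alpha_2$. ∎

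**Proof of Theorem 3.**

*The algorithm.* Let the points be $p_1,\dots,p_n$, and put $N=X\sqrt{d+1}$. Use the mechanism in dimension $d+1$, with $\delta_0=\delta/6$ in place of $\delta$, and with
$$a_j=(p_j,1)/N,\qquad b_j=0,\qquad\ell(s)=\min\{1,|s|/\gamma\},\qquad\Delta=20(d+1)/n.$$
Choose $\gamma$ so that $L=(C_1n\log X/\delta)^{C_1}$, for a sufficiently large absolute constant $C_1$. Then $\Lambda=O(\log(n\log X/\delta))$. Taking $C$ large in the theorem makes $\Lambda^2J^3\Delta$ at most any desired constant multiple of $\varepsilon$. In particular, (1) holds in dimension $d+1$.

Every polytope with vertices in the grid is defined by integer inequalities with coefficients bounded by some $Y$ with $\ln Y\le(d+1)^{O(1)}\log X$ [Sch86, Theorem 10.2]. The algorithm has three steps.

1. Sample $y\sim P_S$. Put $u=u(t(y))$, $w_j=e^{u_j}a_j$, $\mu=\sum_jw_j$ and $H=I+\sum_jw_jw_j^\top$.
2. Sample $z\sim\mathcal N(\mu,\nu^2H)$, where $\nu^2=1/(32\Lambda\theta_*)$.
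3. Output $\mathrm{Round}_Y(\tilde x)$, where $\tilde x=(z_1,\dots,z_d)/z_{d+1}$.

Note that $M\theta_*=18\Lambda J^2$ and $\theta_*\ge1/n$.

*Privacy.* By Theorem 4(b), releasing $y$ is $(\varepsilon/2,\delta_0)$-DP. Fix $y\in\mathcal G_S$, and let $u^0,\mu^0,H^0$ be computed at $y$ with record $i$ deleted. In this paragraph, vectors are indexed by $j\ne i$. By (12),
$$u+M\sigma^0(u)=t(y)+\phi,\qquad\text{where }\ \phi_j=\frac{M\,\Pi_{ij}^2}{1-\rho_i}\ge0.$$
By (11) and (12), $\|\phi\|_1\le M\theta_*$ and $\|\phi\|_\infty\le2M\theta_*^2$. Hence $\|\phi\|\le\sqrt2M\theta_*^{3/2}$. For the reduced dataset, $u$ is the minimizer at $t(y)+\phi$ and $u^0$ is the minimizer at $t(y)$. Lemma 5(a) gives $u^0\le u$. Convexity of $\Phi^0$ gives $\langle\phi,u-u^0\rangle\ge\|u-u^0\|^2$, and so $\|u-u^0\|\le\|\phi\|$.

For any coefficient vector $c$, the bounds $\Pi\preceq I$ and (11) give
$$\Big\|H^{-1/2}\sum_j c_jw_j\Big\|\le\|c\|,$$
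$$\Big\|H^{-1/2}\Big(\sum_j c_jw_jw_j^\top\Big)H^{-1/2}\Big\|_F^2=\sum_{j,k}c_jc_k\Pi_{jk}^2\le\theta_*\|c\|^2.$$
Apply these with $c_j=1-e^{u_j^0-u_j}$ and $c_j=1-e^{2(u_j^0-u_j)}$, respectively, and add the contribution of record $i$. We get
$$\nu^{-1}\|H^{-1/2}(\mu-\mu^0)\|\le\nu^{-1}\big(\sqrt{\theta_*}+\|\phi\|\big)=O(\Lambda^{3/2}J^2\theta_*),$$
$$\|H^{-1/2}H^0H^{-1/2}-I\|_F\le\theta_*+2\sqrt{\theta_*}\,\|\phi\|=O(\Lambda J^2\theta_*).$$
By Lemma 12, the laws of $z$ with and without record $i$ are $(O(\Lambda^2J^3\Delta),\delta_0)$-close. For large $C$, they are therefore $(\varepsilon/4,\delta_0)$-close.

Now let $S,S'$ be neighbors. For $y\in\mathcal G_S\cap\mathcal G_{S'}$, their conditional laws of $z$ are $(\varepsilon/2,3\delta_0)$-close. By Theorem 4(a,b), $P_S$ gives the complement of this set mass at most $2\delta_0$. For an event $A$, let $q(y)$ be the conditional probability of $z\in A$ under $S'$. Then
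$$\Pr_S[z\in A]\le5\delta_0+\mathbb E_{y\sim P_S}\min\{1,e^{\varepsilon/2}q(y)\}\le6\delta_0+e^\varepsilon\Pr_{S'}[z\in A].$$
Step 3 is post-processing, so the algorithm is $(\varepsilon,\delta)$-DP.

*Depth.* Write $z=\mu+g$. Since $\mathrm{Err}(0)=0$, Theorem 4 and Gaussian tail bounds show that all of the following hold with probability at least $1-3\delta_0$:
$$y\in\mathcal G_S,\qquad\mathrm{Err}(y)\le n/2,\qquad|w_j^\top H^{-1}g|\le\tfrac14\ \text{ for all }j,\qquad\|H^{-1}g\|\le n.$$
Indeed, each $w_j^\top H^{-1}g$ has variance at most $1/(32\Lambda)$, and each coordinate of $H^{-1}g$ has variance at most $n/(32\Lambda)$. Assume these events. Expanding $g=H(H^{-1}g)$ gives
$$z=\sum_jc_jw_j+h,\qquad c_j\in[\tfrac34,\tfrac54],\qquad\|h\|\le n.$$

Let $k=\lfloor1/(10\theta_*)\rfloor$, and let $A$ be any set of at most $k$ indices. We rewrite $z$ without using the records in $A$. Put
$$b=\sum_{j\in A}c_jw_j,\qquad H_A=I+\sum_{j\notin A}w_jw_j^\top\succeq(1-k\theta_*)H\succeq0.9H.$$
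We have $\|H^{-1/2}b\|\le\frac54k\sqrt{\theta_*}$. Hence $|w_j^\top H_A^{-1}b|\le\frac14$ for all $j$, and $\|H_A^{-1}b\|\le n$. Expanding $b=H_A(H_A^{-1}b)$ gives
$$z=\sum_{j\notin A}c'_jw_j+h',\qquad c'_j\ge\tfrac12,\qquad\|h'\|\le2n.$$
Thus $Nz=V\cdot(\bar p,1)+Nh'$, where $V=\sum_{j\notin A}c_j'e^{u_j}$ and $\bar p\in\operatorname{conv}\{p_j:j\notin A\}$.

Since $\mathrm{Err}(y)\le n/2$ and $k<n/2$, some $j\notin A$ has $|s_j(y)|<\gamma$. For this index, $u_j\ge\ln\frac1{2\gamma}-M\theta_*$, so $V\ge e^{-18\Lambda J^2}/(4\gamma)$. For large $C_1$, we therefore have $N\|h'\|/V\le1/2$ and
$$\|\tilde x-\bar p\|\le\frac{4N^2\|h'\|}V\le32N^2n\,\gamma\,e^{18\Lambda J^2}\le\frac{\tau_Y}{dY}.$$
The last inequality holds because $\ln(1/\gamma)\ge L-1$, while the logarithms of all the other factors are $O(\Lambda J^2)+n^{O(1)}\log X$.

So $\tilde x$ satisfies every defining inequality of $\operatorname{conv}\{p_j:j\notin A\}$ up to $\tau_Y$. By Lemma 10, the output lies in this convex hull. This holds for all $A$ of size at most $k$ simultaneously. Every closed halfspace containing the output therefore contains at least
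$$k+1\ge\frac1{10\theta_*}=\frac n{600J(d+1)}$$
data points. ∎

## 8. Open questions

The exponent of $d$ is now determined for all three problems. It remains open whether $\log\log X$ can be replaced by $\log^*X$ while keeping nearly linear dependence on $d$. It is also open whether the bounds for feasible systems and realizable learning can be attained in polynomial time.
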